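\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\p{\partial}
\def\e{\epsilon}
\def\X{\mathcal X}
\def\N{\mathcal N}
\def\tilde{\widetilde}
\def\hat{\widehat}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Determination of non-analytic spacetimes]{Determination of non-analytic spacetimes from time measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Lorentzian boundary rigidity for metrics in an arbitrary Gevrey class, without assuming any symmetry, field equation or smallness. If a timelike hypersurface is strictly convex in one timelike direction at a point, then the time separations between its points determine the metric in a one-sided neighborhood of that point. In dimension three and higher, they determine up to isometry any domain with strictly null-convex boundary whose light rays are non-trapped and have no cut points. Gevrey classes contain compactly supported functions, so the metric cannot be continued from its jet. We continue instead the conjugacy of the geodesic flows, in the velocity variable.
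\end{abstract}

\maketitle

\section{Introduction}

In travel time tomography one tries to recover a medium from the times that signals need to cross it. For a medium that does not change in time, this is the boundary rigidity problem of Riemannian geometry: is a metric determined by the distances between boundary points? The relativistic version asks whether a spacetime is determined by the proper times of freely falling clocks that start and end on a timelike hypersurface $\Sigma$.

Lassas, Oksanen and Yang \cite{LOY} showed that these measurements give the Taylor series of the metric on $\Sigma$, and deduced a global result for real-analytic spacetimes. The difficulty in going further is that the linearized problem is not elliptic. No timelike covector is conormal to a timelike geodesic, so rapid oscillations of the metric in time are almost invisible. Analyticity and stationarity both exclude such oscillations.

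In this paper we solve the problem for metrics of Gevrey class $G^q$, for every finite $q$. These metrics may depend on time, are dense among smooth metrics, and can be changed in an arbitrarily small open set. Our first theorem says that the measurements determine the metric in an open layer along $\Sigma$. The second says that they determine the whole region enclosed by $\Sigma$, when its light rays behave like the geodesics of a simple Riemannian manifold. Both follow from a unique continuation theorem for maps that conjugate geodesic flows. We do not settle the case of arbitrary $C^\infty$ metrics, because the proof needs the fast polynomial approximation that Gevrey functions admit.

\subsection{Previous literature}

Andersson, Dahl and Howard \cite{ADH} proved the rigidity of certain Lorentzian surfaces, in particular flat ones. Stationary metrics were treated by Uhlmann, Yang and Zhou \cite{UYZ}, and with scattering data by Stefanov \cite{St1}. For analytic metrics, \cite{LOY} was followed by the local theorem of Stefanov \cite{St2} on null scattering data and by the global theorems of Yi and Zhang \cite{YZ}. The boundary rigidity theorem in \cite{YZ} is the closest predecessor of our Theorem \ref{global}. It needs less convexity, but both metrics must be analytic. We know of no earlier theorem giving uniqueness from time separations in a class of metrics that are neither analytic nor symmetric. For the richer data given by the wave equation see \cite{ORS}, and for the instability of the related light ray transform see \cite{BMO}.

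In the Riemannian case, simple surfaces are boundary rigid by Pestov and Uhlmann \cite{PU}. Stefanov, Uhlmann and Vasy \cite{SUV} proved the smooth analogue of Theorem \ref{local} in dimension at least three, at points where the boundary is strictly convex in all directions. Their proof rests on ellipticity.

We borrow several ideas. Complex velocities are used in two-dimensional tomography \cite{No,BP}, and Carleman weights in the frequency dual to the velocity were introduced by Paternain and Salo \cite{PS}. Our estimate combines H\"ormander's commutator method \cite{Ho} with a Gaussian transform in only some of the variables, in the spirit of Tataru \cite{Ta}. Putting the solution of a nonlinear equation into the phase of that transform follows Hanges and Treves \cite{HT}. In the global argument we deform geodesics as in the support theorems of Boman and Quinto \cite{BQ}, and build the isometry from the flows as in \cite{Va,YZ}.

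\section{Statement of the results}

Fix $q\in(1,\infty)$. A smooth function $f$ is called \emph{Gevrey} if on each compact set $|\p^\alpha f|\le C^{1+|\alpha|}\alpha!^q$ for some $C$ and all $\alpha$. A family is \emph{bounded} if one $C$ serves all its members. The class contains cutoff functions, and it is preserved, with uniform bounds, by products, compositions, the inverse function theorem and flows of vector fields \cite{Ko}. Thus one can speak of Gevrey manifolds, hypersurfaces and metrics. All manifolds below have dimension $1+n\ge2$.

The time separation $d(x,y)$ in a spacetime is the supremum of the lengths of the future-pointing causal curves from $x$ to $y$, and is zero if there are none. An open set $\mathcal U$ is \emph{simply convex} if it is a normal neighborhood of each of its points. When $\mathcal U$ is regarded as a spacetime, a positive value of $d$ is the length of the unique geodesic joining the two points.

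Let $\Sigma$ be a timelike hypersurface with a chosen unit normal $\nu$. The Fermi coordinates are given by $(x,r)\mapsto\exp_x(r\nu(x))$. We say that $\Sigma$ is \emph{strictly convex at} $\xi\in T\Sigma$ if $\ddot r(0)<0$ along the geodesic with initial velocity $\xi$. Short chords of $\Sigma$ with directions near $\xi$ then lie in $r\ge0$.

\begin{theorem}\label{local}
Let $\Sigma$ and $\tilde\Sigma$ be Gevrey timelike hypersurfaces in simply convex subsets of Gevrey Lorentzian manifolds $(M,g)$ and $(\tilde M,\tilde g)$. Let $d$ and $\tilde d$ be the time separations of these subsets. Suppose that a diffeomorphism $\Phi:\Sigma\to\tilde\Sigma$ satisfies
\begin{equation}\label{data}
d(x,y)=\tilde d(\Phi(x),\Phi(y)),\qquad x,y\in\Sigma,
\end{equation}
and that $\Sigma$ and $\tilde\Sigma$ are strictly convex at a timelike vector $\xi_0\in T_{x_0}\Sigma$ and at $\Phi_*\xi_0$, respectively. Then, in the Fermi coordinates identified by $\Phi$, we have $g=\tilde g$ in a neighborhood of $x_0$ in $\{r\ge0\}$.
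\end{theorem}

For the global result, let $(M,g)$ be globally hyperbolic and let $N\subset M$ be a closed connected domain with timelike boundary $\Sigma$ and inward normal $\nu$. We call $N$ \emph{null-simple} if the following hold.
\begin{enumerate}
\item[(a)] $\Sigma$ is strictly convex at each of its nonzero null tangent vectors.
\item[(b)] Every null geodesic through an interior point of $N$ reaches $\Sigma$ in both directions.
\item[(c)] The end points of a null geodesic segment in $N$ are not conjugate along it, and no other causal geodesic of $M$ joins them.
\end{enumerate}

\begin{theorem}\label{global}
Let $N$ and $\tilde N$ be null-simple domains with Gevrey boundaries $\Sigma$ and $\tilde\Sigma$ in globally hyperbolic Gevrey spacetimes of dimension at least three. If a diffeomorphism $\Phi:\Sigma\to\tilde\Sigma$ satisfies \eqref{data}, then it extends to an isometry of $N$ onto $\tilde N$.
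\end{theorem}

No foliation by convex hypersurfaces is required, and timelike geodesics far from the light cone may be trapped or have conjugate points.

Both results rest on the next theorem, in which the metrics may have any signature. We write $X$ for the geodesic vector field on $TM$. Geodesics are affinely parametrized, and a map is called \emph{affine} if it takes geodesics to geodesics.

\begin{theorem}\label{ucp}
Let $M$ and $\tilde M$ be Gevrey semi-Riemannian manifolds. Let $\Theta(x,V)\in\tilde M$ be a Gevrey map, defined near $(p,V_p)\in TM\setminus0$ and homogeneous of degree zero in $V$, that takes the orbits of $X$ to geodesics. Let $\psi_0\in C^\infty(M)$ satisfy
\[
\psi_0(p)=0,\quad d\psi_0(p)\ne0,\quad X\psi_0(p,V_p)=0,\quad X^2\psi_0(p,V_p)<0.
\]
If $\Theta(x,V)$ is independent of $V$ when $\psi_0(x)<0$, then near $(p,V_p)$ it is independent of $V$ and is an affine map of $x$.
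\end{theorem}

\section{Examples}

\subsection{Perturbations of the Minkowski space}
Let $N=\R\times\overline B$, where $B$ is the unit ball in $\R^n$, $n\ge2$. If $g$ is uniformly $C^2$-close to the Minkowski metric on $\R^{1+n}$, then $g$ is globally hyperbolic and $N$ is null-simple. Indeed, on vectors of bounded size the exponential map is $C^1$-close to the flat one. Hence two such Gevrey metrics with the same time separations on $\R\times\p B$ are isometric in $N$. The size of the $C^2$-neighborhood depends on neither $q$ nor the Gevrey bounds.

\subsection{Freely falling clocks}
In \cite[Section 3.5]{LOY}, $\Sigma$ is the cone swept out by observers who leave one event with a common speed $c_0\in(0,1)$ and exchange clocks. For $n\ge2$ the Minkowski cone $|x|=c_0t$ is strictly convex at each timelike tangent vector with nonzero angular part. By scaling, strictly convex timelike directions exist near the tip in any spacetime. By Theorem \ref{local}, the experiment determines a Gevrey metric in an open layer inside that part of the cone.

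\subsection{Riemannian manifolds}
For $g=-dt^2+\hat g$, the positive values of $d$ are $((t_2-t_1)^2-\hat d^{\,2})^{1/2}$, where $\hat d$ is the Riemannian distance. Theorem \ref{local} therefore gives local boundary rigidity for Gevrey Riemannian metrics in dimension at least two, with strict convexity needed in only one direction.

\section{Proof of the local determination}

If $\Theta(x,\cdot)$ were holomorphic on a whole projective line of directions, it would be constant. We prove an approximate version of this. First we extend $\Theta$ to complex directions near $V_p$. Then we extend it along complex lines, until only a thin slit around their remaining real directions is left. Finally we show that the jump across the slit is small. The first two steps use the same Carleman estimate.

\subsection{Preliminaries}
The constants $C,c>0$ may change from line to line. They never depend on the parameters $\lambda$, $\e$, $K$ below. We use four standard facts.
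\begin{enumerate}
\item[(A)] A Gevrey function on a closed box is approximated in $C^3$ by polynomials of degree $D$ with error $O(e^{-cD^{1/q}})$. If it has compact support, its Fourier transform is $O(e^{-c|\theta|^{1/q}})$.
\item[(B)] (Markov) A polynomial of degree $D$, bounded by $1$ on a cube of side $l$, has derivatives of order $j$ bounded by $(2D^2/l)^j$ there. Hence it is $O(1)$ within complex distance $O(l/D^2)$ of the cube.
\item[(C)] (Interpolation) On a fixed cube, $\|f\|_{C^1}^2\le C\|f\|_{C^0}\|f\|_{C^2}$, and $\|f\|_{C^j}\le C\|f\|_{L^2}^\theta\|f\|_{C^{j+1}}^{1-\theta}$ with $\theta>0$ depending only on $j$ and the dimension.
\item[(D)] (Two constants theorem) If $f$ is holomorphic in a plane domain, $|f|\le1$, and $|f|\le e^{-T}$ on a boundary arc of harmonic measure $\omega$, then $|f|\le e^{-\omega T}$. In several variables we apply this on complex lines.
\end{enumerate}

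We study systems
\begin{equation}\label{system}
\X Z=\sum_\alpha G_\alpha(t,x,v)Z^\alpha+E,\qquad
\X=\p_t+v\cdot\p_x+F(t,x,v)\cdot\p_v.
\end{equation}
Here $t\in\R$, $x\in\R^n$, $v\in\C^n$, $Z\in\C^{2n+2}$, the sum is finite, and $E$ is an error term. The functions $F$ and $G_\alpha$ are polynomials in $v$ of degree at most three, with real smooth coefficients.

Let $\lambda\ge L\ge1$, $0<\e\le\lambda^{-2}$ and $b\in\R^n$. We call $Z$ an \emph{$(L,\lambda,\e)$-solution at height $b$} if \eqref{system} and the following bounds hold for $|t|\le1$, $|x|\le L$, $|\Re v|\le L$, $\Im v=b$.
\begin{enumerate}
\item[(i)] The coefficients of $F$, and of $G_\alpha$ with $|\alpha|=1$, have $C^1$ norm at most $1/L$.
\item[(ii)] The coefficients of $G_0$ are bounded by $\e$, and those of $G_\alpha$ with $|\alpha|\ge2$ by $(\e\lambda^2)^{-|\alpha|/2}$.
\item[(iii)] $\|Z\|_{C^2}\le\e$ and $|E|\le\e e^{-10\lambda}$.
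\end{enumerate}

We will obtain (i) by rescaling along a real trajectory $(x(t),v(t))$ of $\X$. For $\tau\in(0,1]$ and an invertible matrix $\Lambda$ of bounded norm, substitute
\begin{equation}\label{rescale}
t=t_0+\tau\bar t,\qquad x=x(t)+\tau\Lambda\bar x,\qquad v=v(t)+\Lambda\bar v.
\end{equation}
This preserves the form of \eqref{system}. It multiplies $G_\alpha$ and $E$ by $\tau$, and replaces $F$ by $\tau\Lambda^{-1}(F-F(t,x(t),v(t)))$. For $|\bar x|\le L$, the $C^1$ norm of the coefficients of the new $F$ is at most $CL\tau|\Lambda||\Lambda^{-1}|$ times the $C^2$ norm of the old ones.

\subsection{A Carleman estimate}
Let $0\le\chi\le1$ be a smooth radial function, equal to $1$ for $|\cdot|\le4$ and supported in $|\cdot|<5$. For $\mu>0$, $\zeta\in\R^n$ and $\xi\in\R^{2n+2}$, put
\begin{equation}\label{W}
W(t,x,\zeta,\xi)=\int_{\R^n}e^{-i\lambda\zeta\cdot v-\lambda\mu|v|^2-i\xi\cdot Z(t,x,v+ib)/\e}\chi(\sqrt\mu\,v)\,dv.
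\end{equation}
Given a weight $\phi(t,\zeta)$ and $\mu'>0$, put
\[
U=\chi(\sqrt{\mu'}\,x)e^{\lambda\rho}W,\qquad \rho=\phi-\mu'|x|^2-|\xi|^2.
\]
We write $\|\cdot\|$ for the $L^2$ norm over $|t|\le1$ and all $x,\zeta,\xi$.

\begin{lemma}\label{carleman}
Let $\phi\le2$ be smooth and equal to $-1$ for large $\zeta$. Let $\mathcal O\Subset(-1,1)\times\R^n$ be open, and suppose that $\exp(C_0(\phi-b\cdot\zeta))$ has positive definite Hessian on $\overline{\mathcal O}$ for some $C_0>0$. Then for each $\mu\in(0,1)$ there are $\mu'\in(0,\mu)$ and $L$ such that all $(L,\lambda,\e)$-solutions at height $b$ satisfy
\begin{equation}\label{est}
\|U\|\le e^{\mu\lambda}\big(\|U\|_*+\|\p_xU\|_*+e^{-\lambda}\big),
\end{equation}
where $\|\cdot\|_*$ is the norm over the set where $(t,\zeta)\notin\mathcal O$.
\end{lemma}

\begin{proof}
Convolve $\phi$ in $\zeta$ with a narrow Gaussian. This changes $\phi$ by less than $\mu/3$, preserves the convexity and the bound $\phi\le2$, and makes $\phi$ holomorphic and bounded, with its derivatives, for $|\Im\zeta|\le1$. It suffices to prove \eqref{est} for the new weight, with a constant in place of $e^{\mu\lambda}$. The constants below are independent of $\mu'$ and $L$, provided $L$ is large depending on $\mu'$. Put $h=1/\lambda$ and $\N=\|U\|+e^{-\lambda}$.

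\emph{Step 1: bounds for derivatives.} We claim that
\begin{equation}\label{band}
\big\|\chi(\sqrt{\mu'}x)e^{\lambda\rho}(h\p_{\zeta,\xi})^\alpha W\big\|_{L^2(|\xi|\le5)}\le C^{|\alpha|}\N\quad\text{for all }\alpha.
\end{equation}
Let $z$ denote a complex translation of $(\zeta,\xi)$. By Plancherel's formula, $\|U(\cdot+z)\|\le e^{C\lambda}$ for $|z|\le1$. Since $\N\ge e^{-\lambda}$, the three lines theorem improves this to $e^{C\lambda|z|}\N$. As $\rho$ is Lipschitz for bounded $\xi$, we get
\[
\big\|\chi(\sqrt{\mu'}x)e^{\lambda\rho}W(\cdot+z)\big\|_{L^2(|\xi|\le5)}\le e^{C\lambda|z|}\N .
\]
For $|z|\ge1$ the same bound follows directly from \eqref{W}. Cauchy's inequality on the polydisc with radii $h\alpha_j$ gives \eqref{band}.

\emph{Step 2: the equation.} The function
\[
w_0=\exp\big(-\lambda(\mu|v|^2+\mu'|x|^2+|\xi|^2)-i\xi\cdot Z/\e\big)
\]
satisfies, with $\X$, $F$, $G_\alpha$, $Z$ and $E$ taken at $v+ib$,
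\[
\Big(h\X+2\mu v\cdot F+2\mu'x\cdot(v+ib)+\frac{ih}{\e}\,\xi\cdot\Big(\sum G_\alpha Z^\alpha+E\Big)\Big)w_0=0.
\]
In passing from $w_0$ to $U$, the operators $h\p_t$, $h\p_v$, $v$ and $hZ/\e$ become $h\p_t-\phi_t$, $i\zeta$, $ih\p_\zeta-i\phi_\zeta$ and $ih\p_\xi+2i\xi$. The error $E$ and the derivatives of the cutoffs contribute $O(e^{-2\lambda})$. By \eqref{band} and (ii), the terms with $|\alpha|\ne1$ contribute, on $|\xi|\le5$, at most
\[
Ch\N+\frac{Ch}\e\sum_{|\alpha|\ge2}(\e\lambda^2)^{-|\alpha|/2}(C\e\lambda)^{|\alpha|}\N\le Ch\N.
\]
Write $\psi=\phi-b\cdot\zeta$, $\eta=-ih\p_x$ and $T=\p_t-\eta\cdot\p_\zeta$. We have shown that $\|PU\|_{L^2(|\xi|\le5)}\le Ch\N$, where
\[
P=hT-(T\psi)+P_1.
\]
Here $P_1$ is a polynomial of degree at most four in $h\p_{\zeta,\xi}$. For bounded $(\zeta,\xi)$ and $\sqrt{\mu'}|x|\le5$, its coefficients and their $(\zeta,\xi)$-derivatives are $O(\delta')$ in $C^1$, with $\delta'=\sqrt{\mu'}+1/L$.

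\emph{Step 3: the commutator.} Choose a cutoff $\chi_0(t,\zeta)$, equal to $1$ on $\mathcal O$ and compactly supported in the part of $|t|<1$ where the Hessian is positive. On its support,
\begin{equation}\label{convex}
C_0(T\psi)^2+T^2\psi\ge c(1+|\eta|^2),\qquad\eta\in\R^n.
\end{equation}
The function $U_0=\chi_0\chi(\xi)U$ satisfies
\[
\|U-U_0\|\le\|U\|_*+e^{-\lambda},\qquad\|PU_0\|\le Ch(\N+\|\p_xU\|_*).
\]
Write $P=A-S$, with $A$ skew-symmetric and $S$ symmetric. Then
\[
[A,S]=h\,(T^2\psi)+h(P_2+\eta\cdot P_3),
\]
where $P_2$ and $P_3$ are polynomials of degree at most eight in $h\p_{\zeta,\xi}$ with coefficients $O(\delta')$. We use $\|SU_0\|^2\ge2C_0h\|SU_0\|^2$, apply \eqref{convex} after a Fourier transform in $x$, and bound the other terms by \eqref{band}. This gives
\begin{align*}
\|PU_0\|^2&\ge\|SU_0\|^2+\langle[A,S]U_0,U_0\rangle\\
&\ge ch(\|U_0\|^2+\|\eta U_0\|^2)-C\delta'h\N(\N+\|\eta U_0\|).
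\end{align*}
Hence $\|U_0\|\le C(h+\delta')^{1/2}\N+C\|\p_xU\|_*$. For small $\mu'$ and large $L$, the multiple of $\|U\|$ on the right can be absorbed.
\end{proof}

The first application transfers decay from high frequencies to lower ones. It is important that the constant $c_1$ does not depend on $Q$.

\begin{lemma}\label{real}
There is $c_1=c_1(n)\in(0,1/2)$ such that for each $Q\ge3$ there are $\mu\in(0,1/4)$ and $L$ with the following property. Let $Z$ be a real $(L,\lambda,\e)$-solution at height $0$. Suppose that $|Z|\le\e e^{-6\lambda}$ for $|t|\ge1/2$, and that $|W|\le e^{-6\lambda}$ for $Q\le|\zeta|\le2Q$, $|\xi|\le2$. Then
\[
|W(t,0,\zeta,\xi)|\le e^{-c_1\lambda}\quad\text{for }|t|\le1,\ 1\le|\zeta|\le2,\ |\xi|\le1/2.
\]
\end{lemma}

\begin{proof}
Let $\mathcal O=\{|t|<3/4,\ |\zeta|<Q\}$. For large $C_0$ there is a smooth $\phi\le2$, equal to $-1$ for $|\zeta|\ge2Q$, with
\[
\phi=1+C_0^{-1}\log\big(|\zeta|^2+e^{-3C_0}(1+t^2)\big)\quad\text{for }|\zeta|\le Q+1.
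\]
Lemma \ref{carleman} applies to it. As $\phi(t,0)<-1$, we can choose $\mu$ so small that $\phi\le|\zeta|^2/(4\mu)-1$.

Outside $\mathcal O$, the norms of $U$ and $\p_xU$ are $O(\lambda e^{-\lambda})$. Where $|\zeta|\ge2Q$ or $|\xi|\ge2$, this follows from Plancherel's formula. In the rest of $|\zeta|\ge Q$, it follows from the assumption on $W$ and (C). For $|t|\ge3/4$, $|\zeta|\le Q$ and $|\xi|\le2$, it holds because $W$ differs from $(\pi/\lambda\mu)^{n/2}e^{-\lambda|\zeta|^2/(4\mu)}$ by $O(e^{-3\lambda})$, together with its $x$-gradient.

Thus $\|U\|\le1$. Where $1\le|\zeta|\le2$, $|\xi|\le1/2$ and $|x|\le1$, we have $\rho\ge1/2$, so the $L^2$ norm of $W$ there is at most $e^{-\lambda/2}$. Its $C^1$ norm is $O(\lambda)$, and (C) completes the proof.
\end{proof}

The second application is a form of Bochner's tube theorem for \eqref{system}.

\begin{lemma}\label{complex}
There are $c_2\in(0,1/2)$, $\mu\in(0,1/8)$ and $L$ with the following property. Let $Z$ be an $(L,\lambda,\e)$-solution at height $b=(2,0,\dots,0)$. Suppose that $Z$ extends holomorphically in $v$ to $\{|v|\le2L,\ \Im v_1\ge e^{t/2}\}$, with $C^2$ norm at most $\e$. Then
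\[
\Big|\int_\R e^{-i\lambda v_1-\lambda\mu v_1^2}Z(0,0,v_1+2i,0)\chi(\sqrt\mu\,v_1)\,dv_1\Big|\le\e e^{-(1+c_2)\lambda}.
\]
\end{lemma}

\begin{proof}
Write $\zeta=(\zeta_1,\zeta')$ and $v=(v_1,v')$, and put
\[
\omega=\min\Big(2,\ (2-e^{t/2})|\zeta_1|+\sum_{j\ge2}|\zeta_j|\Big).
\]
For $\zeta$ in a given orthant, shift $v_1$ in \eqref{W} by $-i(2-e^{t/2})\operatorname{sgn}\zeta_1$ and the other $v_j$ by $-i\operatorname{sgn}\zeta_j$. The terms in Stokes' formula that contain $\nabla\chi$ carry a factor $e^{-15\lambda}$ if $\mu$ is small. Plancherel's formula gives
\begin{equation}\label{apriori}
\|e^{\lambda\omega}W\|_{L^2_\zeta}+\|e^{\lambda\omega}\p_xW\|_{L^2_\zeta}\le Ce^{2|\xi|+(n+1)\mu\lambda}.
\end{equation}
Near the point $o$ where $t=0$, $\zeta_1=1$, $\zeta'=0$, set
\[
\phi=(2-e^{t/2})\zeta_1+|\zeta'|^2-\tfrac1{20}\big(t^2+(\zeta_1-1)^2\big).
\]
Extend $\phi$ so that it equals $-1$ outside a small neighborhood of $o$, and so that $\phi<\omega$ except at $o$. At $o$, the kernel of $d(\phi-2\zeta_1)$ consists of the vectors $(2a,-a,\zeta')$, and the Hessian of $\phi$ on such a vector is $a^2/2+2|\zeta'|^2$. So Lemma \ref{carleman} applies, with $\mathcal O$ a small ball around $o$.

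There is $c_0\in(0,1)$, independent of $\mu$, such that $\phi\le\omega-c_0$ outside $\mathcal O$. By \eqref{est} and \eqref{apriori},
\[
\|U\|\le C\lambda e^{-(c_0-(n+2)\mu)\lambda}.
\]
Consider the slab $|t|,|x|,|\zeta_1-1|,|\xi|\le1/\lambda$. In it we have $\phi\ge1-C/\lambda$ inside $\mathcal O$ and, after decreasing $c_0$, $\omega\ge1+c_0$ outside $\mathcal O$. For small $\mu$ and large $\lambda$, the $L^2$ norm of $W$ on the slab is therefore at most $e^{-(1+c_0/2)\lambda}$.

By Plancherel's formula in $\zeta'$, the same bound holds, up to a power of $\lambda$, for
\[
I(t,x,v',\zeta_1,\xi)=\int e^{-i\lambda\zeta_1v_1-\lambda\mu v_1^2-i\xi\cdot Z(t,x,v+ib)/\e}\chi(\sqrt\mu\,v)\,dv_1
\]
on the ball of radius $1/\lambda$ around $(0,0,0,1,0)$. Shifting $v_1$ as before gives $\|I\|_{C^2}\le C\lambda^2e^{-(1-2\mu)\lambda}$ on this ball. By (C), at the center,
\[
|\p_\xi I|\le C\lambda^Ce^{-(1+\theta c_0/2-2\mu)\lambda}.
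\]
It remains to take $\mu$ small and then $L$ large.
\end{proof}

\subsection{Continuation in the velocity}
Let $X=V^i\p_i-\Gamma^k(V,V)\p_{V^k}$ in coordinates $(t,x_1,\dots,x_n)$. We identify a homogeneous function of $V$ with its restriction to $V=(1,v)$, and put
\[
\mathcal B=\{|t|\le1,\ |x_j|\le3,\ |v_j|\le3\},\qquad
\mathcal E=\mathcal B\cap\big(\{|t|\ge1/2\}\cup\{x_n\le0\}\big).
\]
Let $u:\mathcal B\to\R^{1+n}$ be homogeneous of degree zero and satisfy
\begin{equation}\label{second}
X^2u=H(t,x,u;V,Xu),
\end{equation}
where $H$ is a vector-valued quadratic form in its last two arguments, with coefficients defined for $|u_j|\le1$.

\begin{proposition}\label{main}
There is $\delta=\delta(n,q)>0$ with the following property. Let $\Gamma$, $u$ and the coefficients of $H$ range over a bounded Gevrey family. Suppose that $\Gamma$, and the coefficients of the terms of $H$ that contain $V$, have $C^2$ norm at most $\delta^2$. There is $c>0$ such that, for all sufficiently large $K$, the bounds
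\[
|u|\le e^{-(\log K)^3}\ \text{on }\mathcal B,\qquad |u|\le e^{-K^4}\ \text{on }\mathcal E
\]
imply $|u(t,x,v)-u(t,x,0)|\le e^{-K^c}$ on $c\mathcal B$. Both $c$ and the threshold for $K$ depend only on the family.
\end{proposition}

\begin{proof}
The pair $Z=(Z_1,Z_2)=(\delta u,Xu)$ satisfies
\begin{equation}\label{first}
\X Z_1=\delta Z_2,\qquad\X Z_2=H(t,x,Z_1/\delta;V,Z_2)+\Gamma^0(V,V)Z_2,
\end{equation}
with $F^j=v_j\Gamma^0(V,V)-\Gamma^j(V,V)$. Using (A), replace $Z$ and the coefficients of $H$ by polynomials of degree $D=\lfloor K^{4q}\rfloor$, and keep the notation. We obtain a system \eqref{system} with $|E|\le e^{-K^3}$ on $\mathcal B$ and $|Z|\le e^{-K^3}$ on $\mathcal E$. Its linear terms have coefficients $O(\delta)$ in $C^1$.

Put $\e=\exp(-\frac13(\log K)^3)$. By (B), (C) and the equation, $\|Z\|_{C^2}$ and the coefficients of $G_0$ are at most $\e$, and the coefficients of $G_\alpha$ are at most $K^{C|\alpha|}$. So condition (ii) holds, also after the rescaling \eqref{rescale}, whenever $\lambda\le K^C$ and $\e$ is replaced by a number in $[K\e,\e^{1/2}]$. This covers all the uses below. We call a quantity \emph{negligible} if it is $O(e^{-K^c})$ for some $c>0$.

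\medskip
\emph{Step 1: extension to a complex ball.} Put $\varrho=7/c_1$ and $Q=\varrho^{8q+1}$, and take $\mu$ and a large $L$ from Lemma \ref{real}. Fix $\delta$ so small that (i) holds after any rescaling \eqref{rescale} within $\mathcal B$ that has $t_0=0$, $\tau=1$ and a scalar $\Lambda\in(0,1]$. Let $k_*>0$ be a small constant. For $L\le\lambda\le K$ and $0\le j\le J=\lceil\log K/\log\varrho\rceil$, put
\[
\lambda_j=\varrho^{J-j}\lambda,\qquad k_j=\varrho^{-8q(J-j)}k_*,\qquad\e_j=4^jK\e.
\]
Thus $\lambda_j\le\varrho K^2$ and $\e_j\le K^C\e$. Let $W_j(t,x,v_0;\zeta,\xi)$ be the transform \eqref{W} of $v\mapsto Z(t,x,v_0+k_jv)$, with parameters $\lambda_j$, $\e_j$ and $b=0$. We claim that
\begin{equation}\label{Wj}
|W_j|\le e^{-c_1\lambda_j}\quad\text{for }1\le|\zeta|\le2,\ |\xi|\le1/2,
\end{equation}
along all the trajectories of $\X$ that have $|x|+|v_0|\le1-10L\sum_{i\le j}k_i$ at $t=0$.

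Since $k_0\le D^{-2}$, fact (B) allows us to shift $v$ by $-i\zeta/|\zeta|$ in $W_0$. This gives $|W_0|\le Ce^{-(1-\mu)\lambda_0}$, and hence \eqref{Wj} for $j=0$.

Suppose that \eqref{Wj} holds for $j$. In the original variable, the window of $W_j$ is the Gaussian with exponent $\mu\lambda_j/k_j^2$, up to an error $e^{-16\lambda_j}$. The window of $W_{j+1}$ is wider, so it is the convolution of the former with a Gaussian measure. This measure has bounded mass, and its mass outside the ball of radius $5k_{j+1}/\sqrt\mu\le Lk_{j+1}$ is $O(e^{-15\lambda_{j+1}})$. As $\lambda_j/k_j=Q\lambda_{j+1}/k_{j+1}$ and $\e_{j+1}=4\e_j$, we get
\[
|W_{j+1}|\le C(e^{-c_1\lambda_j}+e^{-15\lambda_{j+1}})\le e^{-6\lambda_{j+1}}\quad\text{for }Q\le|\zeta|\le2Q,\ |\xi|\le2.
\]
This holds at $(t,x,v(t))$ with $|x-x(t)|\le Lk_{j+1}$, for each trajectory allowed at stage $j+1$. Rescale along that trajectory with $\Lambda=k_{j+1}$. Lemma \ref{real} then gives \eqref{Wj} for $j+1$.

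Let $a=\mu/k_*$, and let $\chi_*$ be a Gevrey cutoff supported in $|v|<2$ and equal to $1$ for $|v|\le1$. Lebeau's inversion formula (see \cite{De}) states that $\chi_*Z=(2\pi)^{-n}\int I(v,\theta)\,d\theta$, where
\[
I(v,\theta)=\int e^{i\theta\cdot(v-z)-a|\theta|(v-z)^2}\Big(1+ia(v-z)\cdot\frac\theta{|\theta|}\Big)\chi_*(z)Z(t,x,z)\,dz.
\]
By \eqref{Wj} and (C), $\p_\xi W_J$ and $\p_\xi\p_\zeta W_J$ are $O(e^{-c\lambda})$ at $\xi=0$, $|\zeta|=1$. Taking $\lambda=k_*|\theta|$, we find that
\[
|I|\le K^C\e e^{-c|\theta|}\quad\text{for }|\theta|\le K\text{ and real }x,v\text{ with }|x|,|v|\le1/8.
\]
For bounded complex $v$ we have $|I|\le C\e e^{C|\theta|}$. By (D), $|I|\le K^C\e$ on a fixed complex ball around $v=0$.

Put $Z'=(2\pi)^{-n}\int_{|\theta|\le K}I\,d\theta$. For the original Gevrey function $(\delta u,Xu)$, the integral over $|\theta|>K$ is negligible by (A). Hence $Z'-Z$ is negligible for small real $v$, and by (C) so are its first derivatives. Using (D) once more, we find $K_0=K^c$ such that, for $(t,x)$ in a fixed real cube and $v$ in a fixed complex ball around the origin:
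\begin{itemize}
\item $Z'$ is holomorphic in $v$ and a polynomial of degree at most $D$ in $(t,x)$, and $\|Z'\|_{C^2}\le K^C\e$;
\item $Z'$ solves \eqref{system} with $|E|\le e^{-K_0}$, and $|Z'|\le e^{-K_0}$ when $x_n\le0$.
\end{itemize}

\medskip
\emph{Step 2: extension to the complement of a slit.} We now take $s=x_n$ as time, $y=(t,x_1,\dots,x_{n-1})$ as position, and $V=(\sigma,w,1)$. For some constant $C_1\ge1$, the function
\[
Y(s,y,\sigma,w)=(Z_1',\sigma Z_2')\big|_{v=(w,1)/\sigma}
\]
is holomorphic for $|\sigma|\ge C_1$, $|w_j|\le1$. By homogeneity it solves the version of \eqref{first} in this chart, with error $O(|\sigma|^2e^{-K_0})$. That is again a system \eqref{system}, with velocity $(\sigma,w)$. From now on $\X$ and $F$ refer to it, and the symbols $\mu,L,J,k_j,\e_j$ are given new values.

Let $Y_\infty$ be the polynomial part of the Laurent series of $Y$ in $\sigma$. Integrating clockwise, put
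\[
B(s,y,w,r)=\frac1{2\pi}\oint_{|\sigma|=C_1}e^{-ir\sigma}Y\,d\sigma,\qquad r\in\R.
\]
Then $|B|\le K^C\e e^{C_1|r|}$, and $Y=Y_\infty+\int_0^{\pm\infty}e^{ir\sigma}B\,dr$ for $\pm\Im\sigma>C_1$. We will lower the exponential rate $C_1$ in small steps.

Take $c_2,\mu,L$ from Lemma \ref{complex}, and $\beta\in(0,1/2)$ with $(1-c_2)(1+\beta)\le e^{-\beta}$. Let $l,\gamma_0,\tau_0,c_3,c_4$ be small positive constants, chosen in this order. Put
\begin{gather*}
J=\lfloor c_4\log K\rfloor,\qquad\Delta=l/(2J),\qquad\gamma=\gamma_0\Delta,\qquad\tau=\tau_0\Delta,\\
k_j(s)=C_1e^{s/(2\tau)-\beta j},\qquad R_j=c_3^jK_0/(2C_1),\qquad\e_j=K^{C_2(j+1)}\e,
\end{gather*}
where $C_2$ is a large constant. Note that $\e_J\le\e^{2/3}$. Let $\mathcal R_j$ be the real cube in $(s,y,w)$ centered at the origin with half-side $l-j\Delta$. We claim that for $0\le j\le J$,
\begin{equation}\label{Bj}
|B|\le\e_je^{k_j(s)|r|}\quad\text{on }\mathcal R_j,\text{ for }|r|\le R_j.
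\end{equation}
For $s\le0$ this holds because $|B|\le Ce^{-K_0/2}$. It also holds where $k_j(s)\ge C_1$. In particular it holds for $j=0$.

Assume \eqref{Bj} for $j$. Fix $(s_0,y_0,w_0)\in\mathcal R_{j+1}$ with $s_0>0$ and $k_{j+1}(s_0)<C_1$, and put $k=(1+\beta)k_j(s_0)$. Then $1/K\le k\le4C_1$. We treat $0<r\le R_{j+1}$; negative $r$ is symmetric. Put $\lambda=kr$. If $\lambda<L$, the new bound follows from the old one, so we assume $\lambda\ge L$.

Consider the set
\[
|s-s_0|\le\tau,\quad|y-y_0|\le\Delta/4,\quad|\Re w-w_0|\le\Delta/4,\quad|\Im w|\le3Lk\gamma.
\]
Applying (D) in $w$, on half-discs of radius $\Delta/2$, we obtain on this set, for small $\gamma_0$,
\[
|B(\cdot,r')|\le\e_je^{(k_j(s)+C|\Im w|/\Delta)r'}\le\e_je^{(1+\beta)k_j(s)r'},\qquad0\le r'\le R_j.
\]
Define
\[
Y^\pm=Y_\infty+\int_0^{\pm R_j}e^{ir'\sigma}B(\cdot,r')\,dr'.
\]
Let $A=20LC_1$, and restrict to $|\sigma|\le10A$. For $\Im\sigma\ge(1+\beta)k_j(s)$ we have $|Y^+|\le K^C\e_j$. On a slightly smaller set the same holds for the $C^2$ norm. To see this, use Cauchy's inequality in $w$, and (B) in $(s,y)$ on cubes of side $K^{-2}$, where $k_j(s)R_j$ varies by $O(1)$.

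Let $E^+$ be the error with which $Y^+$ solves the system. For real $w$ in that set and $|\sigma|\le5A$, $\Im\sigma\ge2k$, we have
\begin{equation}\label{error}
|E^+|\le K^C\e_je^{-cR_j\Im\sigma},\qquad|Y^+-Y|\le K^C\e_je^{-cR_j\Im\sigma},
\end{equation}
the second provided that $\max(|\Re\sigma|,\Im\sigma)\ge3C_1$. Indeed, both functions are holomorphic in $\sigma$. They are at most $K^C\e_j$ for $\Im\sigma\ge\sqrt e\,k$, and at most $K^C\e_je^{-cR_j}$ for $\Im\sigma\ge2C_1$. Now apply (D) on rectangles. Away from the lateral sides, the harmonic measure of the top side is at least a constant times the height above the bottom side.

For $\sigma_0\in[-A,A]$, rescale by \eqref{rescale} along the real trajectory through $(s_0,y_0,\sigma_0,w_0)$, with the above $\tau$ and $\Lambda=k\operatorname{diag}(1,\gamma,\dots,\gamma)$. Condition (i) holds since $\tau/\gamma=\tau_0/\gamma_0$ is small. Condition (iii) holds with $K^C\e_j$ in place of $\e$, by \eqref{error} and $r\le c_3R_j$. The region $\Im\sigma\ge(1+\beta)k_j(s)$ becomes $\Im\bar v_1\ge e^{\bar t/2}$. So Lemma \ref{complex} gives, at $(s_0,y_0,w_0)$,
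\begin{equation}\label{gain}
\Big|\int_S e^{-ir\sigma-a(\sigma-2ik-\sigma_0)^2}Y^+\,d\sigma\Big|\le K^C\e_je^{(1-c_2)\lambda},
\end{equation}
where now $a=\lambda\mu/k^2$ and $S=[-2A,2A]+2ik$.

To return to $B$, put
\[
\vartheta(\sigma)=\sqrt{a/\pi}\int_{-A}^Ae^{-a(\sigma-2ik-\sigma_0)^2}d\sigma_0.
\]
In the strip $0\le\Im\sigma\le2k$ we have $|\vartheta|\le e^{4\mu\lambda}$. Moreover $\vartheta=O(e^{-9\lambda})$ there when $|\Re\sigma|=2A$, and $1-\vartheta=O(e^{-9\lambda})$ when $|\Re\sigma|\le A/2$.

Write $2\pi B$ as an integral over the square with half-side $2A$. The lower half contributes $O(K^C\e_j)$. Above the height $2k$, replace $Y$ by $Y^+$, which costs $O(K^C\e_j)$ by \eqref{error}, and lower the contour to $S$. On $S$ and the two remaining vertical pieces, insert $1=\vartheta+(1-\vartheta)$. The part with $\vartheta$ is bounded by integrating \eqref{gain} in $\sigma_0$. In the part with $1-\vartheta$, only $|\Re\sigma|\ge A/2$ matters. There we replace $Y^+$ by $Y$ again and lower the contour to the real axis, obtaining $O(K^C\e_je^{4\mu\lambda})$. Altogether,
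\[
|B|\le K^C\e_je^{(1-c_2)kr}\le\e_{j+1}e^{k_{j+1}(s_0)r}.
\]
This proves \eqref{Bj}.

Now let $Y^\pm$ be defined with $j=J$. Put $\kappa=2C_1e^{-\beta J/2}$ and $s_*=\beta\tau J$, which is a positive constant. Then $\kappa\le K^{-c}$, and $\kappa R_J\ge K_0^{1/2}$ if $c_4$ is small. For $s\le s_*$ we have $k_J(s)\le\kappa/2$. The proof of \eqref{error} now gives the following for real $y,w$ in a fixed cube, $0\le s\le s_*$, $|\sigma|\le5A$ and $\pm\Im\sigma\ge2\kappa$:
\begin{itemize}
\item $|Y^\pm|\le\e^{1/2}$, and $Y^\pm$ solves the system with negligible error;
\item $Y^\pm-Y$ is negligible when $\max(|\Re\sigma|,|\Im\sigma|)\ge3C_1$;
\item $Y^\pm$ is negligible at $s=0$.
\end{itemize}

\medskip
\emph{Step 3: the jump across the slit.} Let $\chi_1(y,w)$ be a Gevrey cutoff, supported in the interior of that cube and equal to $1$ near the origin. Let $\chi_2(\sigma)$ be a Gevrey cutoff, supported in $[-5C_1,5C_1]$ and equal to $1$ on $[-4C_1,4C_1]$. Let $G^{\rm ex}$ be the right-hand side of the system before the polynomial approximation. For $s_1\in[0,s_*]$, $\sigma_1\in[6C_1,7C_1]$ and $\theta\in\R^{2n-1}$, solve the real transport equation
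\begin{gather*}
(\X+G^{\rm ex}\cdot\p_Y+\operatorname{div}_{\sigma,w}F)\varphi=0,\\
\varphi|_{s=s_1}=\chi_1(y,w)e^{i\theta\cdot(y,w)}\chi_2(\sigma)\frac{Y_1}{\sigma-\sigma_1},
\end{gather*}
in which $Y=(Y_1,Y_2)$ is an independent variable. After decreasing $s_*$, the solution exists for $|s|\le s_*$ and small $Y$. It vanishes near the boundary of the product $\mathcal Q$ of the cube and $[-6C_1,6C_1]$. The functions $e^{-C|\theta|}\varphi$ form a bounded Gevrey family.

Replace $\varphi$ by a polynomial of degree $\lfloor\kappa^{-1/4}\rfloor$. If $|\theta|\le K^{c'}$ with $c'$ small, then the equation, the data at $s_1$ and the vanishing near $\p\mathcal Q$ remain true up to negligible errors. By (B), this is still so for complex $\sigma$ and $Y$ with $|\Im\sigma|\le2\kappa$ and $|Y|\le\e^{1/2}$, once $G^{\rm ex}$ and the factor multiplying $Y_1$ in the data are replaced by their polynomial approximations.

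By the chain rule and the divergence theorem, the $s$-derivatives of
\[
I^\pm(s)=\int_{\mathcal Q}\varphi\big(s,y,\sigma\pm2i\kappa,w,Y^\pm(s,y,\sigma\pm2i\kappa,w)\big)\,dy\,d\sigma\,dw
\]
are negligible. At $s=0$ we may replace $Y^\pm$ by $0$, and then $I^+(0)-I^-(0)$ is negligible by Cauchy's theorem. Hence $I^+(s_1)-I^-(s_1)$ is negligible.

In this difference, replace $Y^\pm$ by $Y$ where $|\Re\sigma|\ge3C_1$. By Cauchy's theorem the two lines can then be replaced by the clockwise rectangle with vertices $\pm3C_1\pm2i\kappa$, on which $\chi_2$ can be replaced by $1$. Move the horizontal sides to $\Im\sigma=\pm3C_1$, where $Y^\pm$ can also be replaced by $Y$. Since
\[
\oint\frac{Y_1\,d\sigma}{\sigma-\sigma_1}=2\pi i\big(Y_1|_{\sigma=\sigma_1}-Y_1|_{\sigma=\infty}\big),
\]
we conclude that the Fourier transform in $(y,w)$ of
\[
\chi_1(y,w)\big(u(t,x,(w,1)/\sigma_1)-u(t,x,0)\big),\qquad x_n=s_1,
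\]
is negligible for $|\theta|\le K^{c'}$. This function is Gevrey, so by (A) it is itself negligible. Thus $Z_1'(t,x,v)-Z_1'(t,x,0)$ is negligible on a fixed open set of real $v$, and by (D) also for $v$ near $0$. This proves the proposition for $x_n\ge0$. For $x_n\le0$ it is part of the assumption.
\end{proof}

\subsection{Unique continuation}
The conclusion of Proposition \ref{main} is weaker than its assumption on $\mathcal E$, but far stronger than its assumption on $\mathcal B$. The gain pays for the loss over a long chain of small boxes.

\begin{proof}[Proof of Theorem \ref{ucp}]
In Gevrey coordinates centered at $p$, let $\psi$ be the second order Taylor polynomial of $\psi_0$ plus a small positive multiple of $|x|^2$. Choose a small closed ball $\mathbb B$ around $p$ and a small open cone $\mathcal C$ around $V_p$. We may assume that $\psi\ge\psi_0+c|x|^2$ on $\mathbb B$, and that along every geodesic starting in $\mathbb B\times\mathcal C$ the map $\Theta$ is defined and $X^2\psi<0$ until the geodesic leaves $\mathbb B$. We may also assume that there is a Gevrey vector field $V_0$ on $\mathbb B$, with values in $\mathcal C$, such that $V_0\psi=0$.

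In coordinates on $\tilde M$, put $\Theta_0(x)=\Theta(x,V_0(x))$ and $u=\Theta-\Theta_0$. The geodesic equation of $\tilde M$ gives \eqref{second}, with
\[
H(x,u;V,Z_2)=-\tilde\Gamma(\Theta_0+u)(X\Theta_0+Z_2,X\Theta_0+Z_2)-X^2\Theta_0.
\]
Let $f(x)$ be the quadratic form $H(x,0;\cdot,0)$. It vanishes on an open set if and only if $\Theta_0$ is affine there. Where $\psi_0\le0$ we have $u=0$ and $f=0$. Put
\[
m(a)=\sup\{|f(x)|:x\in\mathbb B,\ \psi(x)\le a\},\qquad0\le a\le a_0,
\]
with $a_0$ small. Only points with $|x|\le C\sqrt a$ contribute, so $m(a)\le C\sqrt a$.

Let $(x,V)\in\mathbb B\times\mathcal C$ and $\psi(x)\le a$. By concavity, one half of the geodesic through $(x,V)$ stays in $\{\psi\le a\}$ until it reaches $\p\mathbb B$. There $\psi_0<0$, so $u=Xu=0$. Gronwall's inequality gives
\begin{equation}\label{gronwall}
|u(x,V)|\le Cm(a).
\end{equation}

We next show that, for small $\ell$, large $K$ and $a+\ell^2\le a_0$,
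\begin{equation}\label{step}
m(a+\ell^2)\le e^{-2(\log K)^3},\ \ m(a)\le e^{-K^5}
\ \Longrightarrow\ m(a+c\ell^2)\le\ell^{-4}e^{-K^c}.
\end{equation}
Let $z$ be a point near $p$ with $a<\psi(z)\le a+c\ell^2$. Choose quadratic polynomials $t,x_1,\dots,x_{n-1}$ that vanish at $z$ together with their covariant Hessians, form coordinates together with $\psi$, and satisfy at $z$
\[
V_0x_j=0,\qquad V_0t=\big(-X^2\psi(z,V_0)/2\big)^{1/2}.
\]
This can be done uniformly in $z$. Put $x_n=\psi-a+t^2$. In these coordinates $V_0(z)$ is parallel to $\p_t$, and $\Gamma^j_{00}(z)=0$ for $j\ge1$.

Rescale by $t=\ell\bar t$ and $x_j=\ell^2\bar x_j/16$. On the box $\mathcal B$ of the new variables, the Christoffel symbols and the coefficients of the terms of $H$ that contain $V$ are $O(\ell)$ in $C^2$, and the Gevrey bounds are uniform. Moreover $\psi\le a+\ell^2$ on $\mathcal B$ and $\psi\le a$ on $\mathcal E$. By \eqref{gronwall}, Proposition \ref{main} applies. The field $V_0$, on which $u$ vanishes, corresponds to $\bar v=O(|\bar t|+\ell)$. Hence $u$ is negligible on a smaller box of fixed size, which contains $z$ if $c$ is small. By (C) and \eqref{second}, so is the rescaled $f$. Undoing the scaling gives \eqref{step}.

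Put $\mathcal L(a)=\log\log(1/m(a))$. This function is non-increasing, and $\mathcal L(0)=\infty$. With $K=e^{T/5}$, \eqref{step} gives
\begin{equation}\label{step2}
C\log\log(1/\ell)\le T\le\min\big(\mathcal L(a),e^{\mathcal L(a+\ell^2)/4}\big)
\ \Longrightarrow\ \mathcal L(a+c\ell^2)\ge cT.
\end{equation}
Let
\[
a_j=\tfrac12a_0(1+2^{-j}),\qquad\ell_j^2=a_j-a_{j+1},\qquad\mathcal L_j=\tfrac12\,4^j\log\log(1/a_0).
\]
We have $\mathcal L(a_0)\ge\mathcal L_0$. Suppose that $\mathcal L(a_j)\ge\mathcal L_j$. Start from $a=0$ with $T=e^{\mathcal L_j/4}$, and apply \eqref{step2} repeatedly with $\ell=\ell_j$. We pass $a_{j+1}$ after at most $C2^j$ steps. If $a_0$ is small, then for all $j$
\[
c^{C2^j}e^{\mathcal L_j/4}\ge e^{\mathcal L_j/8}\ge\max\big(4\mathcal L_j,\ C\log\log(1/\ell_j)\big).
\]
So every step is permitted, and $\mathcal L(a_{j+1})\ge\mathcal L_{j+1}$. Letting $j\to\infty$ gives $m(a_0/2)=0$. The theorem now follows from \eqref{gronwall}.
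\end{proof}

We use two results of \cite{LOY}, namely its Theorem 1 and the proposition preceding the proof of that theorem. First, \eqref{data} implies that $\Phi$ is an isometry of the induced metrics. Second, suppose that for all tangent vectors $\xi$ near a given timelike one, the geodesics with initial velocity $\xi+r\nu$ return to $\Sigma$ for small $r>0$, and likewise for $\tilde\Sigma$. Then \eqref{data} implies that $g$ and $\tilde g$ have the same Taylor series in the Fermi coordinates at the base point. Strict convexity implies this hypothesis.

\begin{proof}[Proof of Theorem \ref{local}]
As an isometry, $\Phi$ is linear in normal coordinates, and hence Gevrey. We regard $g$ and $\tilde g$ as Gevrey metrics in one Fermi chart. By the result just quoted, they agree to infinite order on $\{r=0\}$ near $x_0$. So the metric $\hat g$ that equals $\tilde g$ for $r\ge0$ and $g$ for $r\le0$ is Gevrey.

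Consider a short unit speed $g$-chord of $\Sigma$ with direction near $\xi_0$. The $\tilde g$-geodesic with the same end points also has direction near $\xi_0$, so it lies in $r\ge0$ by convexity. It has the same length by \eqref{data}. Differentiating \eqref{data} shows that the tangential components of the two velocities agree at both ends. The normal components then agree too, since the speeds and the signs agree.

Let $\gamma_0$ be the $g$-geodesic with initial velocity $\xi_0$. Fix a Gevrey hypersurface transversal to $\gamma_0$ slightly before $x_0$. For $(x,V)$ near $(x_0,\xi_0)$, follow the $g$-geodesic backwards to this hypersurface, and then the $\hat g$-geodesic forwards for the same parameter interval. Call the end point $\Theta(x,V)$. This map is Gevrey and homogeneous of degree zero, and it takes the orbits of $X$ to $\hat g$-geodesics.

Each of these geodesics meets $\{r>0\}$ in at most one short chord. By the preceding comparison of chords, $\Theta(x,V)=x$ when $r(x)<0$. Theorem \ref{ucp}, with $\psi_0=r$, shows that $\Theta$ is an affine map $\Theta_0(x)$ near $x_0$. The tensor $\Theta_0^*\hat g$ is parallel for $g$ and equals $g$ where $r<0$, so $\Theta_0$ is an isometry. It is the identity for $r\le0$, and the $r$-lines are geodesics of both metrics. Therefore $\Theta_0$ is the identity near $x_0$.
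\end{proof}

\section{Global determination of the manifold}

Let $N$ and $\tilde N$ be domains with Gevrey timelike boundaries in Gevrey spacetimes. Suppose that $\Phi:\Sigma\to\tilde\Sigma$ extends to a local isometry $\Psi_0$ from a neighborhood $\mathcal W$ of $\Sigma$ in $N$ into $\tilde N$. For an inward vector $\xi$ at $\Sigma$, let $\gamma_\xi$ and $\tilde\gamma_\xi$ be the geodesics with initial velocities $\xi$ and $d\Psi_0\xi$, up to their first returns to the boundaries.

We call a timelike $\xi$ \emph{matched} if the two returns are transversal and occur at the same parameter, the final velocities correspond under $d\Psi_0$, and no point of $\gamma_\xi$ is conjugate to its initial point. On an open conic set $\mathcal D$ of matched vectors, the formula
\begin{equation}\label{Theta}
\Theta(\gamma_\xi(s),\dot\gamma_\xi(s))=\tilde\gamma_\xi(s)
\end{equation}
defines a Gevrey map that is homogeneous of degree zero and takes the orbits of $X$ to geodesics. We call $\xi\in\mathcal D$ \emph{determined} if $\p_V\Theta=0$ along all the chords near $\gamma_\xi$.

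\begin{proposition}\label{chords}
If $\mathcal D$ is connected and contains a determined vector, then all its vectors are determined.
\end{proposition}

\begin{proof}
The determined vectors form an open set. Let $\xi_*\in\mathcal D$ lie in its closure, and let $\xi$ be a determined vector close to $\xi_*$. Use geodesic polar coordinates centered at a point slightly before the start of $\gamma_\xi$. As there are no conjugate points, they give an immersed tube $\{t_0\le t\le t_1,\ |z|\le z_0\}$ in the interior of $N$, with axis $\gamma_\xi$, in which
\[
g=-dt^2+h_{jk}(t,z)\,dz^jdz^k,\qquad h>0.
\]
We choose $t_0$ and $t_1$ so that the parts of the nearby chords with $t\le t_0$ or $t\ge t_1$ lie in $\mathcal W$. The small radius $z_0$ and the bounds for $h$ can be taken independent of $\xi$.

Put $\Theta_0(x)=\Theta(x,\p_t)$ on the tube. Let $S$ be the set of points near which $\Theta_0$ is not affine. This set is closed. It avoids the ends of the tube, where $\Theta=\Theta_0=\Psi_0$, and it avoids the axis, since $\xi$ is determined.

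Let $\psi=\log|z|-\beta e^{At}$. We claim that $A$ and $\beta>0$ can be chosen so that, through each point $(t_*,z_*)$ with $0<|z_*|\le z_0/2$, there is a geodesic close to the axis on which $\psi$ has exactly one critical point, a nondegenerate maximum at $t_*$.

To see this, take the unit speed geodesic with momentum $p=h\,dz/ds=\alpha z_*$ at $(t_*,z_*)$, where $0<\alpha\le\alpha_0$. We have $dz/dt=O(|p|)$ and $dp/dt=O(|p|^2)$. For small $\alpha_0$ it follows that on $[t_0,t_1]$
\[
\frac d{dt}\log|z|=\frac{z\cdot h^{-1}p}{|z|^2\,dt/ds}=\alpha\kappa(t),\qquad C^{-1}\le\kappa\le C,\quad|\dot\kappa|\le C.
\]
Take $A>C^2$, and then $\beta$ with $C\beta Ae^{At_1}<\alpha_0$. We can choose $\alpha$ so that
\[
d\psi/dt=e^{At}\big(\alpha\kappa e^{-At}-\beta A\big)
\]
vanishes at $t_*$. The last factor has negative derivative, which proves the claim.

Fix $c_0$, independent of $\xi$, with $\{\psi\le c_0\}\subset\{|z|<z_0/2\}$. Suppose that $S$ meets $\{\psi<c_0\}$. Let $x_*$ minimize $\psi$ on $S$, and let $V_*$ be the velocity at $x_*$ of the geodesic just constructed. On nearby geodesics, $\psi$ also has a single critical point. So if $(x,V)$ is near $(x_*,V_*)$ and $\psi(x)<\psi(x_*)$, one half of its geodesic reaches an end of the tube without meeting $S$. On that half, $\Theta$ and $\Theta_0$ give geodesics that agree near the end. Hence $\Theta(x,V)=\Theta_0(x)$.

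Theorem \ref{ucp} now gives an affine map near $x_*$ that equals $\Theta_0$ where $\psi<\psi(x_*)$. Both maps take the lines $z=\mathrm{const}$ to geodesics, and these lines enter that region because $\p_t\psi<0$. So the two maps agree near $x_*$, contradicting $x_*\in S$.

Thus $\Theta_0$ is affine on $\{\psi<c_0\}$, which contains a tube of radius independent of $\xi$. If $\xi$ is close enough to $\xi_*$, all the chords near $\gamma_{\xi_*}$ run through this tube from one end to the other. Along them $\Theta=\Theta_0$ in the tube and $\Theta=\Psi_0$ outside it. Hence $\xi_*$ is determined.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
By strong causality, $d$ agrees near each point with the time separation of a simply convex neighborhood, and so does $\tilde d$. In particular $\Phi$ is an isometry. Since $n\ge2$, there are null vectors tangent to $\Sigma$ at each point. By (a), both boundaries are strictly convex at the timelike vectors close to them. Theorem \ref{local} therefore provides the local isometry $\Psi_0$ on a neighborhood $\mathcal W$ of $\Sigma$ in $N$.

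Let $\mathcal K$ be the set of inward future-pointing null vectors at $\Sigma$. Its fibers are connected. By (a) and (b), for $\xi\in\mathcal K$ the geodesics $\gamma_\xi$ and $\tilde\gamma_\xi$ return to the boundaries transversally. The set $\mathcal K_0$ of those $\xi\in\mathcal K$ whose exit points correspond under $\Phi$ is closed. It contains the nearly tangential vectors, since their chords are short and lie in $\mathcal W$.

Let $\xi\in\mathcal K_0$. In a globally hyperbolic spacetime, the causal geodesics with end points in a compact set form a compact family; see \cite[Chapter 9]{BEE}. By (c), for pairs of points near the ends of $\gamma_\xi$, the value of $d$ is thus the length of the unique nearby geodesic when that geodesic is timelike, and is zero otherwise. The same holds for $\tilde d$ and $\tilde\gamma_\xi$. Differentiating \eqref{data} as in the proof of Theorem \ref{local}, we see that all the timelike vectors near $\xi$ are matched. By continuity $\mathcal K_0$ is open, and so $\mathcal K_0=\mathcal K$.

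Each $\xi\in\mathcal K$ now has a conic neighborhood whose timelike part is connected and consists of matched vectors. By Proposition \ref{chords}, either all or none of them are determined, and this alternative is locally constant on $\mathcal K$. The first case holds for nearly tangential $\xi$, hence for all $\xi$.

By (b), formula \eqref{Theta} defines a smooth map near the future null cone at each interior point of $N$. We have shown that $\p_V\Theta=0$ on the timelike side of the cone, and therefore on the cone itself. The cone is connected, so $\Theta$ has a single value $\Psi(x)$ on it and on the adjacent timelike vectors. The map $\Psi$ takes an open set of geodesics through each point to geodesics, so it is affine. It equals $\Psi_0$ near $\Sigma$. Hence the parallel tensor $\Psi^*\tilde g$ equals $g$ on $N$.

Interchanging the two spacetimes gives a local isometry $\tilde\Psi:\tilde N\to N$. For $\xi\in\mathcal K$, the map $\Psi$ takes $\gamma_\xi(s)$ to $\tilde\gamma_\xi(s)$, and $\tilde\Psi$ takes it back. These chords cover $N$ and $\tilde N$. So $\Psi$ is an isometry of $N$ onto $\tilde N$, and it extends $\Phi$.
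\end{proof}

\end{document}
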